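\documentclass{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate, hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gt}{\widetilde{\mathfrak{g}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
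\newtheorem{prop}[defi]{Proposition}
\newtheorem{problem}[defi]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}

\begin{document}
\title{Premet's conjecture on nilpotent varieties in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The paper proves that the nilpotent elements of any finite-dimensional restricted Lie algebra over an algebraically closed field form an irreducible variety. This was conjectured by Alexander Premet in 1989. The proof is the same in every characteristic $p$, including $p=2$ and $p=3$, and uses no classification of simple Lie algebras.

We regard the elements of the Lie algebra as Euler systems of differential equations, and take two steps resembling those by which F\"urnsinn and Hauser solve such equations in characteristic $p$: adjoin the local exponents, then adjoin primitives. The first step shows that every branch of elements with a given positive number of independent exponents degenerates to \emph{all} nilpotent elements. The second produces a substitute for the Borel subalgebras.

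As a consequence, every fibre of Premet's analogue of the adjoint quotient is a disjoint union of irreducible varieties. Applications to nilpotent derivations, commuting varieties and finite fields are given.
\end{abstract}

\section{Introduction}

In a complex reductive Lie algebra of dimension $n$ and rank $s$, the nilpotent elements have three classical properties:
\begin{enumerate}[(i)]
\item They are the common zeros of $s$ homogeneous polynomials and form a variety of dimension $n-s$.
\item Each of them lies in a Borel subalgebra, and the Borel subalgebras form an irreducible projective family.
\item Their variety is therefore irreducible. By Kostant \cite{Kos63}, so are the other fibres of the adjoint quotient.
\end{enumerate}

Now let $\g$ be a finite-dimensional restricted Lie algebra over an algebraically closed field $\kk$ of characteristic $p>0$, and let
\[\NN(\g)=\{x\in\g \mid x^{[p]^e}=0 \text{ for } e\gg0\}\]
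be its \emph{nilpotent variety}. In general $\g$ is not the Lie algebra of an algebraic group. Its maximal tori need not be conjugate and may even have different dimensions. Premet showed that (i) nevertheless remains true if $s$ is the largest dimension of a torus, see \cite{Pre89} and \cite[Thm.~4.2]{Pre03}. He conjectured that $\NN(\g)$ is always irreducible \cite[Conj.~1]{Pre89}.

For Lie algebras of connected algebraic groups the conjecture follows as in (ii). Premet proved it for the Jacobson--Witt algebras with $p>2$ \cite{Pre91}. Skryabin studied the Poisson algebra \cite{Skr02}, Wei, Chang and Lu treated the special algebras \cite{WCL15}, and Wei the Hamiltonian algebras \cite{Wei14}. Chen added the $p$-envelope of the Zassenhaus algebra for $p>3$ and certain semisimple algebras \cite{Che17, Che19}. These proofs depend on explicit knowledge of the algebra in question. Premet remarked in \cite{Pre03} that it was unclear how to approach the conjecture without structure theory. For $p=2$ and $p=3$ no such theory is available, since the classification of simple Lie algebras requires $p>3$ \cite{PS06}.

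We prove the conjecture in full:
\begin{center}
\emph{$\NN(\g)$ is irreducible for every prime $p$ and every $\g$} (Theorem~\ref{thm:main}).
\end{center}

The plan of the proof has a parallel in the work of F\"urnsinn and Hauser on Fuchs' theorem in characteristic $p$ \cite{FH23}. They make all regular singular differential equations solvable by two enlargements of the ring of power series. One adjoins a symbol $t^\rho$ for each local exponent $\rho$. The other, which goes back to Dwork \cite{Dwo90}, adjoins a tower of primitives $z_1,z_2,\ldots$, the \emph{iterated logarithms}. The Euler derivative $\delta$ acts on them by
\begin{equation}\label{eq:logs}
\delta t^\rho=\rho\, t^\rho,\qquad \delta z_1=1,\qquad \delta z_i=(z_1\cdots z_{i-1})^{-1}.
\end{equation}
An element $x\in\g$, acting on a faithful module, defines the Euler system $\delta v=xv$. Its exponents are the eigenvalues of $x$, and $x$ is nilpotent precisely when logarithms suffice to solve it. We carry out analogues of both enlargements for all $x\in\g$ at once. Items (i) to (iii) then take the following form.
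\begin{enumerate}[(i)]
\item Let $Z_j$ consist of the $x$ whose exponents span an $\F_p$-space of dimension at most $j$. It has pure dimension $n-s+j$, and $Z_0=\NN(\g)$. Adjoining the exponents defines a finite cover of $\g$. With its help we show that, for $j\geq1$, \emph{each} irreducible component of $Z_j$ contains the \emph{whole} of $\NN(\g)$.
\item Primitives are adjoined inside $\g$. To a subalgebra $\fb$ of nilpotent elements we add all $y$ whose derivatives $[x,y]$, $x\in\fb$, lie in $\fb$, and we repeat this until a non-zero exponent appears. The subalgebras so obtained have a non-zero ideal of nilpotent elements, a property which is preserved in limits. They replace the Borel subalgebras.
\item A suitable family of these subalgebras sweeps out a component of some $Z_j$ with $j\geq1$. By (i) it sweeps out all of $\NN(\g)$. Irreducibility follows by induction on the dimension, and then extends to the connected components of the other fibres (Theorem~\ref{thm:fibres}).
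\end{enumerate}

\begin{ex}\label{ex:intro}
(a) An illustration of (ii) is the algebra of truncated logarithms
\[\LL_d=\kk[z_1,\ldots,z_d]/(z_1^p-1,\ldots,z_d^p-1),\qquad d\geq1,\]
with the nilpotent derivation $\delta$ given by \eqref{eq:logs}. In $\Der\LL_d$, let $\fb$ be spanned by $\delta,\delta^p,\delta^{p^2},\ldots$ We have $[\delta,z_1\delta]=\delta$ and $[\delta^{p^i},z_1\delta]=0$ for $i\geq1$. So the first logarithm yields the primitive $z_1\delta$ of $\delta$, which is adjoined to $\fb$ in the first step. It fixes $z_1$ and thus has the exponent $1$.

(b) The bracket is indispensable. For $p>2$ the symmetric $2\times2$ matrices of trace zero are closed under $p$-th powers, but the nilpotent ones among them form two lines.
\end{ex}

The proof of Theorem~\ref{thm:main} does not invoke the theorems of \cite{FH23}; that paper's description of $\delta$ enters in Lemma~\ref{lem:logs} and Section~\ref{subsec:der}. Several other ingredients have known sources. Lemma~\ref{lem:dim} is Premet's dimension argument. Varieties of embedded tori, their smoothness and their monodromy were studied by Farnsteiner and Voigt \cite{FV01, Far04}. The tower in (ii) rests on Engel's theorem and resembles the construction of parabolic subgroups by Borel and Tits \cite{BT71}. Our incidence varieties imitate the Grothendieck--Springer resolution. The new steps are Proposition~\ref{prop:confluence} and the extremal choice of a family of subalgebras in Section~\ref{subsec:main}.

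\medskip
{\bf Structure of the paper.} Section~\ref{subsec:euler} introduces the exponents, and Section~\ref{subsec:strata} collects three lemmata on dimensions and families. The exponents are adjoined in Section~\ref{subsec:cover} and the primitives in Section~\ref{subsec:prim}. Section~\ref{subsec:main} proves the conjecture, and Section~\ref{subsec:fibres} treats the other fibres. Section~\ref{sec:app} contains applications and open questions.

\section{Exponents and logarithms}

\subsection{Elements of $\g$ as Euler systems}\label{subsec:euler}

{\bf Conventions.} Varieties are reduced, but not necessarily irreducible. \emph{Subalgebras and ideals are always understood to be restricted.} We set $n=\dim\g$ and $\NN=\NN(\g)$. We fix a faithful restricted $\g$-module $V$ of finite dimension $m$, for instance the restricted enveloping algebra. Thus $\g\subseteq\mathfrak{gl}(V)$, the $p$-map is the $p$-th power of operators, and $\NN(\fb)=\NN\cap\fb$ for each subalgebra $\fb$. We also fix $e$ with $p^e\geq m$.

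The following facts are standard \cite[Ch.~2]{SF88}. The span $\langle x\rangle$ of $x,x^p,x^{p^2},\ldots$ contains both parts of the Jordan decomposition $x=x_{\rm s}+x_{\rm n}$. A \emph{torus} is an abelian subalgebra of semisimple elements. It has a basis of \emph{toral} elements, that is, elements $\tau$ with $\tau^p=\tau$. We write $s(\fb)$ for the largest dimension of a torus in $\fb$. Then $s(\fb)=0$ if and only if $\fb\subseteq\NN$. We put $s=s(\g)$ and fix a torus $\ft\subseteq\g$ of dimension $s$.

\medskip
{\bf Logarithms.} The first lemma explains our terminology.

\begin{lem}\label{lem:logs}
The derivation $\delta$ acts on $\LL_d$ as a single nilpotent Jordan block. An element $x\in\g$ is nilpotent if and only if, for some $d$, the system $\delta v=xv$ has $m$ solutions in $V\otimes\LL_d$ which are linearly independent over $\kk$.
\end{lem}

\begin{proof}
We use the computation of \cite[Sec.~3.3]{FH23}. Number the monomials $z^\alpha$, $0\leq\alpha_i<p$, by $h(\alpha)=\sum\alpha_ip^{i-1}$. We have $\delta z^\alpha=\sum_i\alpha_i z^\alpha(z_1\cdots z_i)^{-1}$. The first non-zero summand has number $h(\alpha)-1$, and the others have smaller numbers. This proves the first claim. The solutions of the system are the linear maps $V^*\to\LL_d$ intertwining the transpose of $x$ with $\delta$. By the first claim they form a space of dimension $\dim\ker x^{p^d}$.
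\end{proof}

{\bf Exponents.} Let $\lambda_1,\ldots,\lambda_m$ be the eigenvalues of $x$ on $V$. Their $\F_p$-span $\Lambda(x)\subseteq\kk$ is the \emph{group of exponents} of $x$, and we set $r(x)=\dim_{\F_p}\Lambda(x)$.

Let $T_j\subseteq\g^j$ be the variety of tuples $\tau=(\tau_1,\ldots,\tau_j)$ of commuting, linearly independent toral elements. Denote the centralizer of $\tau$ in $\g$ by $\fc(\tau)$. For $\rho\in\kk^j$ write $\rho\cdot\tau=\sum\rho_i\tau_i$. The tuples of simultaneous eigenvalues of $\tau$ span $\F_p^j$, so
\begin{equation}\label{eq:span}
\Lambda(\rho\cdot\tau)=\F_p\rho_1+\ldots+\F_p\rho_j.
\end{equation}

Conversely, let $\rho_1,\ldots,\rho_j$ be a basis of $\Lambda(x)$. Expanding the eigenvalues in this basis gives $x_{\rm s}=\rho\cdot\tau$ for commuting, linearly independent operators $\tau_i$ with $\tau_i^p=\tau_i$. They satisfy
\begin{equation}\label{eq:moore}
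x^{p^{e+l}}=\sum_{i=1}^j\rho_i^{p^{e+l}}\tau_i,\qquad 0\leq l<j.
\end{equation}
The Moore determinant $\det(\rho_i^{p^{e+l}})$ is non-zero exactly when the $\rho_i$ are $\F_p$-independent. Hence $\tau$ is unique, has entries in $\langle x\rangle$, and depends regularly on $(x,\rho)$. In particular $\tau\in T_j$. Together with \eqref{eq:span} this shows
\[s(\fb)=\max\{r(x)\mid x\in\fb\}\]
for every subalgebra $\fb$.

The group of exponents is recorded by the additive polynomial
\[P_x(X)=\prod_{a\in\F_p^m}\Big(X-\sum_{i} a_i\lambda_i\Big)=\prod_{\lambda\in\Lambda(x)}(X-\lambda)^{p^{m-r(x)}}=\sum_{i=0}^m\varphi_i(x)X^{p^{m-i}}.\]
By the first expression the $\varphi_i$ are homogeneous polynomial functions on $\g$, with $\varphi_0=1$. By the second,
\begin{equation}\label{eq:rank}
r(x)=\max\{i\mid\varphi_i(x)\neq0\}.
\end{equation}
So $\varphi_i=0$ for $i>s$, and the non-empty fibres of
\[\varphi=(\varphi_1,\ldots,\varphi_s):\g\to\kk^s\]
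are the sets on which $\Lambda(x)$ has a given value. Up to order, signs and $p$-th powers, the $\varphi_i$ are the polynomials of \cite{Pre89}.

\subsection{Dimensions and families}\label{subsec:strata}

For $0\leq j\leq s$ set $Z_j=\{x\in\g\mid r(x)\leq j\}$. Thus $\NN=Z_0\subseteq Z_1\subseteq\ldots\subseteq Z_s=\g$.

\begin{lem}\label{lem:dim}
Every irreducible component $Z$ of $Z_j$ has dimension $n-s+j$ and contains an element $x\in\ft$ with $r(x)=j$.
\end{lem}

\begin{proof}
By \eqref{eq:rank}, $Z_j$ is the cone defined by $\varphi_{j+1},\ldots,\varphi_s$. Hence $Z$ contains $0$ and has dimension at least $n-s+j$. The affine dimension theorem gives
\[\dim(Z\cap\ft)\geq\dim Z+s-n\geq j.\]
By \eqref{eq:span}, $Z_j\cap\ft$ is the union of the finitely many $j$-dimensional subspaces of $\ft$ spanned by toral elements. So both inequalities are equalities. For $j\geq1$ the set $Z_{j-1}\cap\ft$ has dimension $j-1$ and cannot contain $Z\cap\ft$.
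\end{proof}

The lemma applies to each subalgebra $\fb$ in place of $\g$. In particular $\NN(\fb)$ has pure dimension $\dim\fb-s(\fb)$.

\begin{lem}\label{lem:family}
Let $B$ be an irreducible variety and $E\subseteq B\times\g$ a vector subbundle whose fibres $\fb_\beta$ are subalgebras. Let $j$ be the maximum of the $s(\fb_\beta)$. Then $B^\circ=\{\beta\mid s(\fb_\beta)=j\}$ is open in $B$. If $\NN(\fb_\beta)$ is irreducible for all $\beta\in B^\circ$, then
\[E^{\rm nil}=\{(\beta,x)\mid\beta\in B^\circ,\ x\in\NN(\fb_\beta)\}\]
is irreducible of dimension $\dim E-j$.
\end{lem}

\begin{proof}
The set $B^\circ$ is the image of $\{\varphi_j\neq0\}$ under the open map $E\to B$. Inside the irreducible variety $E|_{B^\circ}$, the subset $E^{\rm nil}$ is defined by $\varphi_1,\ldots,\varphi_j$. Each of its components therefore has dimension at least $\dim B+f$, where $f=\operatorname{rank}E-j$. The fibres of $E^{\rm nil}\to B^\circ$ are irreducible of dimension $f$. So each component has dimension exactly $\dim B+f$, dominates $B^\circ$, and contains the whole fibre over a general point. There can be only one such component.
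\end{proof}

\begin{lem}\label{lem:smooth}
The variety $T_j$ is smooth, so that its irreducible components are open and pairwise disjoint. Over each of them the centralizers $\fc(\tau)$ form a vector bundle.
\end{lem}

\begin{proof}
Choose $\F_p$-independent $\rho_1,\ldots,\rho_j\in\kk$. Let $\Lambda$ be their span and $P(X)=\prod_{\lambda\in\Lambda}(X-\lambda)$. This polynomial is additive and separable. So $x\mapsto P(x)$ maps $\g$ to itself, and its zero set $S$ consists of the semisimple $x$ with $\Lambda(x)\subseteq\Lambda$. By \eqref{eq:span} and \eqref{eq:moore}, the map $\tau\mapsto\rho\cdot\tau$ identifies $T_j$ with the open subset $\{\varphi_j\neq0\}$ of $S$, and $\fc(\tau)=\ker\ad(\rho\cdot\tau)$.

Let $x_0\in S$. Write $\g=\fc\oplus\fc'$ with $\fc$ the kernel and $\fc'$ the image of $\ad x_0$, and let ${\rm pr}:\g\to\fc$ be the projection. The differential of $x\mapsto x^{p^i}$ at $x_0$ is $(\ad x_0)^{p^i-1}$. Hence the differential of $P$ at $x_0$ acts on $\fc$ as the non-zero scalar $P'(0)$. The zero set of ${\rm pr}\circ P$ is therefore smooth at $x_0$. For $x$ near $x_0$ the map $\ad x$ is injective on $\fc'$. As $[x,P(x)]=0$, the condition $P(x)\in\fc'$ then forces $P(x)=0$. So $S$ agrees with this smooth zero set near $x_0$.

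For $x\in S$ the operator $\ad x$ is diagonalizable with eigenvalues in the finite set $\Lambda$. Its characteristic polynomial, and hence its rank, is thus locally constant on $S$.
\end{proof}

\subsection{Adjoining the exponents}\label{subsec:cover}

We now treat the exponents as additional variables. Define
\[\gt=\{(x,\rho)\in\g\times\kk^s\mid\rho_1,\ldots,\rho_s\text{ span }\Lambda(x)\text{ over }\F_p\},\]
with projection $\pi:\gt\to\g$. If $\sigma$ is a toral basis of $\ft$, the condition reads $P_x=P_{\rho\cdot\sigma}$, so $\gt$ is closed. The map $\pi$ is surjective. It is finite, because the $\rho_i$ are roots of the monic polynomial $P_x$. The group $\GL_s(\F_p)$ acts on $\gt$ through $\rho$, and it is transitive on each fibre of $\pi$. This has two consequences.
\begin{enumerate}[(A)]
\item Every irreducible component $G$ of $\gt$ maps onto $\g$ and has dimension $n$. Indeed, some component maps onto $\g$, and its translates cover $\gt$.
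\item The preimage $\pi^{-1}(\ft)$ is the union of the finitely many $s$-dimensional linear spaces
\[\Delta_\sigma=\{(\rho\cdot\sigma,\rho)\mid\rho\in\kk^s\},\]
where $\sigma$ runs through the ordered toral bases of $\ft$.
\end{enumerate}

Fix $1\leq j\leq s$. Let $L=\kk^j\times\{0\}\subseteq\kk^s$, and let $L^\circ\subseteq L$ be the open subset where $\rho_1,\ldots,\rho_j$ are $\F_p$-independent. For $A\subseteq\gt$ and $M\subseteq\kk^s$ write $A_M=A\cap(\g\times M)$, and write $A_\rho\subseteq\g$ for the fibre of $A$ over $\rho$. Note that $\pi(\gt_L)=Z_j$.

\begin{prop}[Confluence of exponents]\label{prop:confluence}
Let $1\leq j\leq s$, and assume that $\NN(\fc(\tau))$ is irreducible for all $\tau\in T_j$.
\begin{enumerate}[(a)]
\item For every irreducible component $G$ of $\gt$, the variety $G_L$ is irreducible.
\item Every irreducible component of $Z_j$ contains $\NN$.
\item Let $\rho\in L^\circ$. As $G$ varies, the fibres $G_\rho$ are irreducible of dimension $n-s$, and any two of them are equal or disjoint.
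\end{enumerate}
\end{prop}

\begin{proof}
(a) We proceed in three steps.

\emph{Step 1: irreducible open subsets of $\gt_L$.} Put
\[F=\{(\tau,\nu)\mid\tau\in T_j,\ \nu\in\NN(\fc(\tau))\}.\]
By \eqref{eq:span} and \eqref{eq:moore}, the map $(\rho,\tau,\nu)\mapsto(\sum_{i\leq j}\rho_i\tau_i+\nu,\rho)$ identifies $L^\circ\times F$ with the open subset $\gt_{L^\circ}$ of $\gt_L$. Let $C$ be a component of $T_j$ for which $C^\circ=\{\tau\in C\mid s(\fc(\tau))=s\}$ is non-empty, and let $F_C\subseteq F$ be the preimage of $C^\circ$. By Lemmata~\ref{lem:family} and~\ref{lem:smooth} and the hypothesis, $F_C$ is open in $F$ and irreducible. So $L^\circ\times F_C$ is an irreducible open subset of $\gt_L$.

\emph{Step 2: each component $A$ of $G_L$ is the closure of such a subset.} The variety $G_L$ is defined in $G$ by $s-j$ equations, so $\dim A\geq n-s+j$. As $\pi$ is finite, Lemma~\ref{lem:dim} shows that $\dim\gt_L=n-s+j$. Hence $A$ is a component of $\gt_L$, and $\pi(A)$ is a component of $Z_j$. By the same lemma, $A$ contains a point $(x,\rho)$ with $x\in\ft$ and $r(x)=j$. Then $\rho\in L^\circ$. The tuple $\tau\in T_j$ attached to $(x,\rho)$ has its entries in $\langle x\rangle\subseteq\ft$, so $\fc(\tau)\supseteq\ft$. Thus $\tau\in C^\circ$, where $C$ is the component of $T_j$ through $\tau$. The component $A$ meets the irreducible open set $L^\circ\times F_C$ and is therefore its closure.

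\emph{Step 3: $C$ depends only on $G$.} Let $G^{\rm reg}\subseteq G$ be the open subset where all $s$ coordinates of $\rho$ are $\F_p$-independent. It is non-empty by (A). Formula \eqref{eq:moore} defines a morphism $G^{\rm reg}\to T_s$. Keeping the first $j$ entries gives a morphism $G^{\rm reg}\to T_j$. As $G^{\rm reg}$ is irreducible, its image lies in one component $C(G)$ of $T_j$.

Return to the point $(x,\rho)$ of Step 2. The map $G\to\g$ is finite and surjective, $G$ is irreducible and $\g$ is normal. By the going-down theorem there is an irreducible closed subset of $G$ which contains $(x,\rho)$ and maps onto $\ft$. By (B) it equals some $\Delta_\sigma$. Now $x=\sum_{i\leq j}\rho_i\sigma_i$, and the uniqueness of $\tau$ gives $\tau=(\sigma_1,\ldots,\sigma_j)$. On the other hand, a general point of $\Delta_\sigma$ lies in $G^{\rm reg}$ and is sent to $(\sigma_1,\ldots,\sigma_j)$. Hence $C=C(G)$.

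The variety $G_L$ is non-empty, as it contains $(0,0)$. We have shown that its only component is the closure of $L^\circ\times F_{C(G)}$.

(b) By (a), $Z_j$ is the union of the finitely many irreducible closed sets $\pi(G_L)$. So each of its components is one of them. The only point of $\gt$ above $x\in\NN$ is $(x,0)$. By (A) this point lies in every $G$, and hence in every $G_L$.

(c) By the proof of (a), $G_{L^\circ}=L^\circ\times\overline{F_{C(G)}}$, with the closure taken in $F$. Under the identification of $\gt_\rho$ with $F$, the fibre $G_\rho$ thus becomes $\overline{F_{C(G)}}$. This is irreducible of dimension $n-s$ and lies over $C(G)$. Different components of $T_j$ are disjoint, and the claim follows.
\end{proof}

\section{The nilpotent variety}

\subsection{Adjoining primitives}\label{subsec:prim}

For a subalgebra $\fb$, the elements all of whose derivatives along $\fb$ lie in $\fb$ form the normalizer
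\[\fb^+=\{y\in\g\mid[\fb,y]\subseteq\fb\}.\]
It is a subalgebra and contains $\fb$ as an ideal. We borrow a term from finite group theory.

\begin{defi}
A subalgebra of $\g$ is \emph{$p$-local} if it has a non-zero ideal consisting of nilpotent elements. We denote by $\Gamma_D$ the set of $p$-local subalgebras of dimension $D$, viewed as a subset of the Grassmannian $\Gr(D,\g)$.
\end{defi}

\begin{lem}\label{lem:local}
\begin{enumerate}[(a)]
\item Every non-zero $x\in\NN$ lies in a $p$-local subalgebra.
\item If $\fb\subseteq\NN$ is a subalgebra different from $0$ and $\g$, then $\fb^+$ is $p$-local and strictly larger than $\fb$.
\item The set $\Gamma_D$ is closed in $\Gr(D,\g)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take $\langle x\rangle$.

(b) The elements of $\fb$ act nilpotently on $\g/\fb\neq0$. By Engel's theorem they annihilate a common non-zero vector, so $\fb^+\neq\fb$. The required ideal of $\fb^+$ is $\fb$.

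(c) For $1\leq d\leq D$ consider the pairs $(\fu,\fb)\in\Gr(d,\g)\times\Gr(D,\g)$ such that $\fb$ is a subalgebra, $\fu$ is an ideal of $\fb$, and $\fu\subseteq\NN$. In local frames of the tautological bundles these conditions are polynomial identities, so the pairs form a projective variety. The set $\Gamma_D$ is the union of the projections of these $D$ varieties.
\end{proof}

So the tower $\langle x\rangle\subset\langle x\rangle^+\subset\langle x\rangle^{++}\subset\ldots$ keeps growing until it reaches $\g$ or acquires a non-zero exponent. Having a non-zero exponent is an open condition and may be lost in a limit. Part (c) allows us to resume the tower when this happens. We shall therefore work in the largest possible dimension, where it cannot be resumed.

\subsection{The irreducibility theorem}\label{subsec:main}

\begin{thm}[Premet's conjecture]\label{thm:main}
Let $\g$ be a finite-dimensional restricted Lie algebra over an algebraically closed field of any characteristic $p>0$. Then $\NN(\g)$ is irreducible.
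\end{thm}

\begin{proof}
We use induction on $n=\dim\g$. We may assume $\NN\neq\{0\}$.

\emph{Step 1: two reductions.} If $\g$ has a non-zero ideal $\fu\subseteq\NN$, then $\NN$ is the preimage of $\NN(\g/\fu)$ under a linear surjection, hence irreducible.

Suppose next that $\g$ has a non-zero central torus $\fz$, and consider $\NN\to\NN(\g/\fz)$. This map is surjective: if $x$ is nilpotent modulo $\fz$, then $x_{\rm s}\in\fz$, and $x_{\rm n}$ has the same image as $x$. It is injective: if $x$ and $x+z$ are nilpotent with $z\in\fz$, then $z$ is nilpotent and so $z=0$. It is finite, being a linear projection of a closed cone which meets the kernel only in $0$. So it is a homeomorphism, and $\NN$ is irreducible.

We may thus assume that all $p$-local subalgebras and all centralizers of non-zero tori are proper subalgebras. By induction their nilpotent varieties are irreducible. In particular, Proposition~\ref{prop:confluence} applies for every $1\leq j\leq s$.

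\emph{Step 2: the choice of a dimension.} Let $N_1,\ldots,N_c$ be the irreducible components of $\NN$. They all have dimension $n-s>0$. The union $U_D\subseteq\g$ of the members of $\Gamma_D$ is closed, because $\Gamma_D$ is projective. By Lemma~\ref{lem:local}(a) each $N_i$ lies in some $U_D$. From now on let $D$ be the \emph{largest} integer such that $U_D$ contains at least one of the $N_i$. Then
\[N_i^\circ=N_i\setminus\bigcup_{D'>D}U_{D'}\]
is dense and open in $N_i$, for every $i$. By Lemma~\ref{lem:local}(b),
\begin{equation}\label{eq:toral}
s(\fb)\geq1\quad\text{for every }\fb\in\Gamma_D\text{ which meets some }N_i^\circ.
\end{equation}
Indeed, otherwise $\fb^+$ would be a $p$-local subalgebra of dimension greater than $D$ meeting $N_i^\circ$.

\emph{Step 3: the choice of a family.} Consider the incidence variety
\[I=\{(\fb,x)\in\Gamma_D\times\NN\mid x\in\fb\},\]
which is proper over $\NN$. Call an irreducible closed subset of $I$ \emph{dominant} if its image in $\NN$ is one of the $N_i$. Dominant subsets exist by the choice of $D$. Let $n-s+\kappa$ be their largest dimension. Then
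\begin{equation}\label{eq:kappa}
\text{the fibre of $I\to\NN$ over a general point of any $N_i$ has dimension at most $\kappa$.}
\end{equation}
To see this, decompose the preimage of $N_i$ into irreducible components. Those which are not dominant miss the general fibre. The others have general fibres of dimension at most $\kappa$.

Among all dominant subsets of dimension $n-s+\kappa$, choose $Y$ such that the closure $B$ of its image in $\Gamma_D$ has the \emph{smallest} dimension. Renumber so that $Y$ maps onto $N_1$. Any irreducible closed subset of $I$ containing $Y$ is again dominant, so $Y$ is an irreducible component of $I$. Let
\[E=\{(\fb,x)\mid\fb\in B,\ x\in\fb\}\]
be the tautological bundle over the irreducible projective variety $B$. Define $j$, $B^\circ$ and $E^{\rm nil}$ as in Lemma~\ref{lem:family}. Some member of $B$ meets $N_1^\circ$, so $j\geq1$ by \eqref{eq:toral}.

By Lemma~\ref{lem:family}, $E^{\rm nil}$ is an irreducible subset of $I$. It contains the part of $Y$ above $B^\circ$, which is dense in $Y$. Therefore
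\begin{equation}\label{eq:Y}
Y=\overline{E^{\rm nil}}\qquad\text{and}\qquad\dim E=n-s+\kappa+j.
\end{equation}

\emph{Step 4: the family sweeps out a component of $Z_j$.} Let $Z$ be the image of $E$ in $\g$. It is irreducible, and it is closed since $B$ is projective. It lies in $Z_j$, so $\dim Z\leq n-s+j$ by Lemma~\ref{lem:dim}. By the theorem on fibre dimensions and \eqref{eq:Y}, every fibre of $E\to Z$ has dimension at least
\begin{equation}\label{eq:fibre}
\dim E-\dim Z\geq\kappa.
\end{equation}
Now $Z$ contains $N_1$. The fibre of $E$ over a general point of $N_1$ lies in $I$, and so has dimension at most $\kappa$ by \eqref{eq:kappa}. Hence equality holds in \eqref{eq:fibre}, and $\dim Z=n-s+j$. Thus $Z$ is an irreducible component of $Z_j$. As $j\geq1$, Proposition~\ref{prop:confluence}(b) yields
\[\NN\subseteq Z.\]

\emph{Step 5: conclusion.} Take any component $N_i$. Its preimage in $E$ is a closed subset of $I$. By Step 4 this subset maps onto $N_i$, with all fibres of dimension at least $\kappa$. So it has an irreducible component $Y'$ which maps onto $N_i$ and has dimension at least $n-s+\kappa$. Thus $Y'$ is a dominant subset of the largest dimension. Its image in $\Gamma_D$ lies in $B$, and is dense in $B$ by the minimality of $\dim B$. The part of $Y'$ above $B^\circ$ is therefore dense in $Y'$. This part lies in $E^{\rm nil}$, so $Y'\subseteq Y$ by \eqref{eq:Y}. Projecting to $\g$ we obtain $N_i\subseteq N_1$. Hence $\NN=N_1$.
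\end{proof}

\begin{rem}
Step 2 has to treat all components at the same time. The choice of $Y$ in Step 3 gives no control over the component onto which $Y$ maps, and $j\geq1$ is needed whichever it is.
\end{rem}

\subsection{The other fibres}\label{subsec:fibres}

By Theorem~\ref{thm:main}, the hypothesis of Proposition~\ref{prop:confluence} is always satisfied. We obtain a counterpart of Kostant's theorem.

\begin{thm}\label{thm:fibres}
Let $\g$ be any finite-dimensional restricted Lie algebra over $\kk$.
\begin{enumerate}[(a)]
\item Every connected component of every fibre of $\varphi:\g\to\kk^s$ is irreducible of dimension $n-s$.
\item For every irreducible component $G$ of $\gt$, all fibres of $G\to\kk^s$ are irreducible of dimension $n-s$.
\item Every irreducible component of every $Z_j$ contains $\NN$.
\end{enumerate}
\end{thm}

\begin{proof}
For the fibres over $0$ and for $j=0$, this is Theorem~\ref{thm:main}. Any other non-empty fibre of $\varphi$ has the form $\{x\mid\Lambda(x)=\Lambda\}$, with $\Lambda$ of dimension $j\geq1$. Choose a basis $\rho_1,\ldots,\rho_j$ of $\Lambda$ and put $\rho=(\rho_1,\ldots,\rho_j,0,\ldots,0)\in L^\circ$. The fibre is then the union of the $G_\rho$, and (a) follows from Proposition~\ref{prop:confluence}(c). So does (b), since $\GL_s(\F_p)$ permutes the components $G$ and moves each non-zero $\rho$ into some $L^\circ$. Part (c) is Proposition~\ref{prop:confluence}(b).
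\end{proof}

\section{Examples and applications}\label{sec:app}

\subsection{Nilpotent derivations}\label{subsec:der}

Let $\OO$ be a finite-dimensional commutative local $\kk$-algebra with maximal ideal $\fm$ and residue map $\varepsilon:\OO\to\kk$. Call a nilpotent derivation $x$ of $\OO$ \emph{logarithmic} if $(\OO,x)$ is isomorphic to some $(\LL_d,\delta)$, where $\LL_0=\kk$. The following normal form is a variant of Premet's normal form for regular nilpotent derivations \cite{Pre91}.

\begin{lem}\label{lem:normal}
A nilpotent derivation $x$ of $\OO$ is logarithmic if and only if the linear forms $\varepsilon\circ x^i$, $i\geq0$, span the dual space of $\OO$.
\end{lem}

\begin{proof}
The condition says that $\fm$ contains no non-zero $x$-stable subspace. It holds for $(\LL_d,\delta)$, since by Lemma~\ref{lem:logs} every non-zero $\delta$-stable subspace contains $1$.

Conversely, assume the condition. The Taylor map $a\mapsto\sum_i\varepsilon(x^ia)\,w^{(i)}$ embeds $\OO$ into the divided power algebra in one variable $w$. It turns $x$ into the derivation $w^{(i)}\mapsto w^{(i-1)}$. Being stable under this derivation, the image is spanned by the $w^{(i)}$ with $i<M=\dim\OO$. It is closed under multiplication, so $\binom Mi\equiv0\bmod p$ for $0<i<M$. Hence $M=p^d$ for some $d$. The same argument identifies $(\LL_d,\delta)$ with the same image.
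\end{proof}

\begin{cor}\label{cor:log}
Let $\g\subseteq\Der\OO$ be a subalgebra containing a logarithmic derivation. Then the logarithmic derivations are dense in $\NN(\g)$.
\end{cor}

\begin{proof}
They form an open subset by Lemma~\ref{lem:normal}, and $\NN(\g)$ is irreducible.
\end{proof}

\begin{ex}
(a) For $\g=\Der\LL_d$, the Jacobson--Witt algebra, $\NN(\g)$ is the closure of the orbit of $\delta$ under $\Aut\LL_d$. This is the density statement of \cite{Pre91}, now also for $p=2$.

(b) Let $\OO$ be the divided power algebra with basis $u^{(\alpha)}$, where $0\leq\alpha_i<q_i=p^{n_i}$ for $1\leq i\leq l$. Let $\g\subseteq\Der\OO$ be the $p$-envelope of $W(l;\underline n)=\bigoplus_i\OO\partial_i$. The derivation
\[x=\partial_1+u_1^{(q_1-1)}\partial_2+u_1^{(q_1-1)}u_2^{(q_2-1)}\partial_3+\ldots\]
sends each monomial other than $1$ to its predecessor in the numbering by $\alpha_1+q_1\alpha_2+q_1q_2\alpha_3+\ldots$ So it is logarithmic, and the general nilpotent element of $\g$ is the Euler derivative on $n_1+\ldots+n_l$ iterated logarithms. Chen \cite{Che17} treated $l=1$ for $p>3$ and raised the case of arbitrary $l$.
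\end{ex}

\subsection{Further consequences}

{\bf Cosets.} The theorem implies a relative version of itself.

\begin{cor}
Let $\fa$ be an ideal of $\g$ and let $x\in\g$ be nilpotent. Then $\NN\cap(x+\fa)$ is irreducible.
\end{cor}

\begin{proof}
We may assume $x\notin\fa$ and $\g=\fa+\langle x\rangle$. Then $\g/\fa$ has a basis $\bar x,\bar x^p,\ldots,\bar x^{p^{d-1}}$, with $\bar x^{p^d}=0$. Let $U$ be the set of $y\in\NN$ whose class $\bar y$ has a non-zero coefficient at $\bar x$. It is open in $\NN$, hence irreducible. For $y\in U$ the equation $\sum_{i<d}c_i\bar y^{p^i}=\bar x$ is a triangular linear system with invertible diagonal. Its solution $(c_i(y))$ is regular on $U$. The morphism $y\mapsto\sum c_i(y)y^{p^i}$ retracts $U$ onto $\NN\cap(x+\fa)$.
\end{proof}

For example, let $\partial$ be a nilpotent derivation of $\OO$, and apply this to the ideal $\g\otimes\OO$ of $(\g\otimes\OO)\rtimes\langle\partial\rangle$. It follows that the systems $\partial v=Av$, $A\in\g\otimes\OO$, for which $\partial-A$ is nilpotent form an irreducible variety.

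\medskip
{\bf Commuting pairs.} Let $\g$ be the Lie algebra of a connected reductive group $H$. Premet determined the components of the variety of commuting nilpotent pairs in $\g$ in good characteristic \cite{Pre03}. In bad characteristic the centralizer $\fc(x)$ of $x$ in $\g$ may be larger than the Lie algebra of its centralizer in $H$. Theorem~\ref{thm:main} applies to it all the same.

\begin{cor}
In every characteristic, each irreducible component of $\{(x,y)\in\NN\times\NN\mid[x,y]=0\}$ is the closure of $H\cdot(\{x\}\times\NN(\fc(x)))$ for some $x\in\NN$.
\end{cor}

\begin{proof}
These sets are irreducible by Theorem~\ref{thm:main} and cover the variety. They are finite in number, since $H$ has finitely many orbits in $\NN$ \cite[Sec.~2.8]{Jan04}.
\end{proof}

{\bf Finite fields.} Let $\g_0$ be a restricted Lie algebra of dimension $n$ over $\F_q$, and let $s=s(\g_0\otimes\overline{\F}_q)$. Its nilpotent variety is geometrically irreducible of dimension $n-s$. The Lang--Weil estimate \cite{LW54} gives the following.

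\begin{cor}
As $l\to\infty$, the number of nilpotent elements of $\g_0\otimes\F_{q^l}$ is $q^{l(n-s)}\big(1+O(q^{-l/2})\big)$.
\end{cor}

\subsection{Outlook}

Our arguments concern the topology of $\NN$. They do not determine its ideal or its singularities. They also leave the family $B$ in the proof of Theorem~\ref{thm:main} unspecified. Borel subalgebras of a reductive Lie algebra contain a torus of dimension $s$, whereas we only know that the general member of $B$ contains a non-zero torus.

\begin{problem}
For which $\g$ does a general nilpotent element lie in a proper subalgebra $\fb$ with $s(\fb)=s(\g)$?
\end{problem}

It would also be interesting to know whether $\NN$ is unibranch at each of its points, as the nilpotent cone of a complex reductive Lie algebra is.

\end{document}
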